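\documentclass[11pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\calclayout

\numberwithin{equation}{subsection}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{mainThm}{Theorem}
\theoremstyle{definition}
\newtheorem{eg}[subsubsection]{Example}
\newtheorem{Rem}[subsubsection]{Remark}

\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\frakm}{\mathfrak{m}}

\title[Semicontinuity of minimal log discrepancies]{On the semicontinuity of minimal log discrepancies in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

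\begin{document}

\begin{abstract}
We study the lower semicontinuity conjecture for minimal log discrepancies, and we show that it is false in every positive characteristic and in mixed characteristic. Our counterexamples are $\mathbb{Q}$-factorial and terminal, and they have no boundary. In characteristics $2$, $3$ and $5$ they exist in dimension four, and in characteristic $p$ they exist in every dimension $n \ge \sqrt{2p}+4$. The same construction gives purely log terminal pairs for which precise inversion of adjunction, from the normalization of the boundary, fails.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Let $X$ be a normal variety over an algebraically closed field $k$, and assume that $K_X$ is $\mathbb{Q}$-Cartier. The \emph{minimal log discrepancy} $\mld_x(X)$ at a closed point $x$ is the infimum of the log discrepancies of the divisors over $X$ with center $x$. It equals $\dim X$ at a smooth point, and one expects it to drop as the singularity gets worse. The \emph{lower semicontinuity conjecture} of Ambro \cite{Ambro} makes this precise. It predicts that
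\[
    X(k) \to \mathbb{R} \cup \{-\infty\}, \qquad x \mapsto \mld_x(X)
\]
is lower semicontinuous for the Zariski topology, and that the same is true for pairs. The conjecture was formulated in characteristic zero, but the statement makes sense in every characteristic, where it has been studied in \cite{Ishii, Shibata}. We will show that it fails in every positive characteristic, and also in mixed characteristic. Our results say nothing about characteristic zero.

\subsection{Main results} Let $k$ be an algebraically closed field of characteristic $p>0$. Our first result concerns dimension four, the lowest dimension not covered by Ambro's theorem in characteristic zero.

\begin{mainThm}[Theorem \ref{Thm:Main}] \label{Thm:IntroFourfold}
If $p \in \{2,3,5\}$, then there is a $\mathbb{Q}$-factorial terminal affine fourfold $X$ over $k$, an irreducible curve $C \subset X$ and a point $o \in C(k)$ such that
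\[
    \mld_o(X)=3, \qquad \mld_x(X)=2+\tfrac{1}{p} \quad \text{for all } x \in C(k) \setminus \{o\}.
\]
\end{mainThm}

For an arbitrary prime we have to let the dimension grow.

\begin{mainThm}[Theorem \ref{Thm:Main}] \label{Thm:IntroAllPrimes}
For every integer $n \ge \sqrt{2p}+4$ there is a $\mathbb{Q}$-factorial terminal affine variety $X$ of dimension $n$ over $k$, an irreducible curve $C \subset X$ and a point $o \in C(k)$ with the following properties.
\begin{enumerate}
    \item The minimal log discrepancy is constant on $C(k) \setminus \{o\}$, and it is strictly larger at $o$.
    \item For fixed $p$, the difference between these two values tends to infinity with $n$.
    \item For $n$ in one residue class modulo $p$, the divisor $K_X$ is Cartier.
\end{enumerate}
\end{mainThm}

All these varieties are quotients of affine space by a $p$-closed vector field. Among log canonical quotients of this kind, the order of growth $\sqrt{p}$ cannot be improved, see Proposition \ref{Prop:SmallDimension}.

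\begin{eg}
If $p=2$, then $X$ is the quotient of $\aff^4=\spec k[x,y,z,t]$ by
\[
    \delta=(x^2+t^2x)\,\partial_x+(y^2+t^2y)\,\partial_y+t^2z\,\partial_z,
\]
and $C$ is the image of the $t$-axis. Along $C \setminus \{o\}$ the transversal singularity is $\frac{1}{2}(1,1,1)$. Blowing up the $t$-axis before taking the quotient produces an exceptional divisor $E$ of discrepancy $\frac{1}{2}$. Near a general point of the fiber over $o$ this model is smooth, the functions $b=x(x+t^2)/z$, $c=(z/x)^2$ and $t$ are part of a system of coordinates, and $E$ has equation $b^2c+t^4=0$. Thus $E$ has multiplicity two along the fiber $b=t=0$, while it has multiplicity one along the other fibers. Blowing up a fiber gives log discrepancy $2+2 \cdot \frac{1}{2}$ in the first case and $2+\frac{1}{2}$ in the second. Theorem \ref{Thm:IntroFourfold} asserts that no other divisor has smaller log discrepancy.
\end{eg}

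\subsubsection{Inversion of adjunction} Let $S \subset X$ be a prime Cartier divisor with normalization $S^{\nu}$. Precise inversion of adjunction, cf. \cite[Chapter 17]{FlipsAbundance}, is the prediction that the minimal log discrepancies of $(X,S)$ at points of $S$ can be computed on $S^{\nu}$ equipped with the different.

\begin{mainThm}[Theorem \ref{Thm:Adjunction}] \label{Thm:IntroAdjunction}
There is a purely log terminal pair $(X,S)$ over $k$, with $X$ terminal and $S$ a prime Cartier divisor, such that $S^{\nu} \to S$ is a homeomorphism, the different is zero, and
\[
    \mld_o(X,S) < \mld_o(S^{\nu})
\]
for some $o \in S(k)$.
\end{mainThm}
The divisor $S$ in our example is smooth in codimension one but not normal, see Remark \ref{Rem:NotNormal}.

\subsubsection{Mixed characteristic} In the arithmetic setting, linear actions of cyclic groups already give counterexamples. Let $\zeta$ be a primitive $p$-th root of unity.

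\begin{mainThm}[Theorem \ref{Thm:Mixed}] \label{Thm:IntroMixed}
Let $n>p$, and let $X$ be the quotient of $\aff^{n} \times \aff^n$ over $\mathbb{Z}[\zeta]$ by the automorphism $(u,y) \mapsto (\zeta u, y+u)$ of order $p$. Then $x \mapsto \mld_x(X)$ is not lower semicontinuous on the closed points of $X$.
\end{mainThm}
For $p=2$, the scheme $X$ is the symmetric square of $\aff^n_{\mathbb{Z}}$.

\subsection{Motivation and earlier work} Much of the interest in lower semicontinuity comes from a theorem of Shokurov \cite{Shokurov}: together with the ascending chain condition for minimal log discrepancies, it implies termination of flips. Theorem \ref{Thm:IntroFourfold} shows that this route to termination is closed in characteristics $2$, $3$ and $5$ from dimension four on, and Theorem \ref{Thm:IntroAllPrimes} closes it in every characteristic $p$ in large dimension. \smallskip

In characteristic zero, lower semicontinuity was proved by Ambro in dimension at most three and for toric varieties \cite{Ambro}. It is also known for smooth varieties \cite{EMY}, for normal local complete intersections \cite{EM}, for quotient singularities \cite{Nakamura} and for a class of klt hyperquotient singularities \cite{NS1}. Nakamura and Shibata \cite{NS2} found counterexamples in characteristic zero to precise inversion of adjunction, along a divisor that is not klt, and to a variant of the conjecture that compares the fibers of a family. That variant is different from the conjecture above, which concerns the points of a single variety. In positive characteristic, Shibata \cite{Shibata} proved lower semicontinuity on smooth varieties for ideals with exponent below the log canonical threshold, and Ishii \cite{Ishii} studied the question for Mather--Jacobian discrepancies. \smallskip

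Our methods have the following sources. The canonical bundle formula for the quotient by a vector field goes back to Rudakov and Shafarevich \cite{RS}. Posva \cite{Posva1, Posva2} used it to compute discrepancies of such quotients and to construct pathological singularities and families, and part (1) of Proposition \ref{Prop:Discrepancy} is a form of this computation. The numerical condition $r(r-1)/2 \ge p$ in Section \ref{Sec:VectorFields} comes from the work of Yasuda \cite{Yasuda} and Tonini--Yasuda \cite{TY} on linear actions of $\mathbb{Z}/p\mathbb{Z}$ and $\alpha_p$. The degeneration of $\mu_p$ to $\alpha_p$ that underlies our examples is that of Tate and Oort \cite{TO}.

\subsection{Proofs of the main theorems} We work with vector fields $\delta$ on affine space satisfying $\delta^p=\lambda^{p-1}\delta$, where $\lambda=t^N$ for an invariant coordinate $t$. Such a vector field generates an action of $\mu_p$ where $t \neq 0$, and an action of $\alpha_p$ where $t=0$. Suppose that $z$ is a coordinate with $\delta z=\lambda z$. At a fixed point of $\mu_p$ it contributes only $1/p$ to the minimal log discrepancy. Since $\alpha_p$ acts trivially on $z$, we may hope that it contributes $1$ at the origin.

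\subsubsection{} To make this precise, we attach to a divisor $F$ over affine space the least amount $\sigma(F)$ by which $\delta$ raises orders of vanishing along $F$. We always have $\sigma(F) \le \ord_F(\lambda)$. If the inequality is strict, then $z$ does contribute at least $1$, and the log discrepancy on the quotient is an integer. It remains to deal with the divisors centered at the origin for which $\sigma(F)=\ord_F(\lambda)$. We choose the other components of $\delta$ so that the log discrepancy grows at least linearly with $\sigma(F)$, and then these divisors become irrelevant for large $N$. This proves Theorems \ref{Thm:IntroFourfold} and \ref{Thm:IntroAllPrimes}.

\subsubsection{} If instead $N=1$, then the divisors of the second kind do matter on $X$, but they have no counterpart on the normalization of $\{t=0\}$. This proves Theorem \ref{Thm:IntroAdjunction}. For Theorem \ref{Thm:IntroMixed} we write down a resolution. None of our arguments relies on general resolution of singularities.

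\subsection{Outline of the paper} In Section \ref{Sec:Prelim} we recall log discrepancies and compute how they change under the quotient by a vector field. In Section \ref{Sec:Multiplicative} we treat the fixed points of $\mu_p$. In Section \ref{Sec:Counterexamples} we construct our examples and prove Theorems \ref{Thm:IntroFourfold}, \ref{Thm:IntroAllPrimes} and \ref{Thm:IntroAdjunction}. In Section \ref{Sec:Mixed} we prove Theorem \ref{Thm:IntroMixed}.

\section{Preliminaries} \label{Sec:Prelim}
Until Section \ref{Sec:Mixed}, all varieties, derivations and differentials are over an algebraically closed field $k$ of characteristic $p>0$.

\subsection{Log discrepancies} We refer to \cite[Section 2.1]{Kollar} for details. Let $X$ be a normal variety of dimension $n$ such that $K_X$ is $\mathbb{Q}$-Cartier. A \emph{divisor over $X$} is a prime divisor $E$ on a normal variety with a birational morphism to $X$, and we identify it with its valuation $\ord_E$. These are exactly the normalized discrete valuations of $k(X)/k$ that have a center on $X$ and whose residue field has transcendence degree $n-1$, see \cite[Lemma 2.45]{KM}. The valuation ring $\calo_E$ is regular and essentially of finite type over $k$, so $\Omega_{\calo_E}$ is free of rank $n$.

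The \emph{log discrepancy} of $E$ is
\[
    A_X(E)=1+\ord_E(\varphi)-\ord_E(\divi_X \varphi),
\]
where $\varphi$ is any nonzero rational $n$-form and the last term is the coefficient of $E$ in the pullback of the $\mathbb{Q}$-Cartier divisor $\divi_X \varphi$. For a point $\xi$ of positive codimension in the scheme $X$, we let $\mld_{\xi}(X)$ be the infimum of $A_X(E)$ over the divisors $E$ with center $\xi$. We call $X$ \emph{terminal} if $A_X(E)>1$ for all exceptional $E$, and \emph{log canonical} if $A_X(E) \ge 0$ for all $E$. For a prime Cartier divisor $S$ we put $A_{X,S}(E)=A_X(E)-\ord_E(S)$ and define $\mld_{\xi}(X,S)$ accordingly. The pair $(X,S)$ is \emph{purely log terminal} if $A_{X,S}(E)>0$ for all exceptional $E$.

\subsubsection{} \label{Sec:Monomial} Let $V$ be smooth and let $f_1, \dots, f_c$ be part of a regular system of parameters at $\xi \in V$. Simple normal crossing pairs are log canonical, see \cite[Corollary 2.11]{Kollar}, so every divisor $F$ with center $\xi$ satisfies
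\begin{equation} \label{Eq:SNC}
    A_V(F) \ge \ord_F(f_1)+\dots+\ord_F(f_c).
\end{equation}
If the $f_i$ form a full regular system of parameters and $w_1, \dots, w_c$ are positive integers with greatest common divisor one, then the weighted blow-up defines the \emph{monomial divisor} $F$ with weights $w_i$. The ideal $\{f \in \calo_{V,\xi} : \ord_F(f) \ge w\}$ is generated by the monomials in the $f_i$ of weight at least $w$, and $A_V(F)=\sum_i w_i$.

\subsection{Quotients by vector fields} \label{Sec:Quotients} Let $V$ be a smooth affine variety of dimension $n$ with function field $L$. Let $\delta$ be a vector field on $V$ such that $\delta^p=h\delta$ for some $h \in L$, and \emph{assume that its zero locus $Z(\delta)$ has codimension at least two}. By Jacobson's correspondence, $L$ has degree $p$ over $K=\ker(\delta:L \to L)$. We write
\[
    q:V \to X=V/\delta:=\spec\left(\calo(V) \cap K\right).
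\]
Since $\calo(V) \cap K$ contains all $p$-th powers, $X$ is a normal variety with function field $K$, and $q$ is a finite homeomorphism. We use $q$ to identify the points of $V$ and $X$. If $f$ is a local equation of a prime divisor on $V$, then $f^p$ is a local equation of a positive multiple of its image. Hence $X$ is $\mathbb{Q}$-factorial.

\begin{Lem} \label{Lem:Basis}
Let $B \subset L$ be a $k$-subalgebra that is stable under some $\delta_1 \in L^{\times}\delta$, and let $f \in B$ be such that $\delta_1 f \in B^{\times}$. Then $1,f,\dots,f^{p-1}$ is a basis of $B$ over $B \cap K$.
\end{Lem}
\begin{proof}
We have $L=K(f)$, and $\partial=(\delta_1 f)^{-1}\delta_1$ is the $K$-derivation $d/df$. It preserves $B$. If $g=\sum_{i \le j}c_if^i$ lies in $B$, with $c_i \in K$ and $j<p$, then $\partial^jg=j!\,c_j$ shows that $c_j \in B$. We conclude by induction on $j$.
\end{proof}
In particular $q$ is flat away from $Z(\delta)$, and so $X \setminus Z(\delta)$ is smooth.

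\subsection{Log discrepancies of quotients} Since $L/K$ is purely inseparable, restriction of valuations is a bijection from the divisors $F$ over $V$ to the divisors $E$ over $X$, and it preserves centers. We have $\ord_F|_K=e \cdot \ord_E$ with $e=e(F) \in \{1,p\}$. Define
\[
    \sigma(F)=\sigma(F,\delta):=\inf_{f \in L^{\times}} \ord_F(\delta f/f).
\]
If $V=\aff^n$ with coordinates $x_i$, then we write $\nabla \cdot \delta=\sum_i \partial(\delta x_i)/\partial x_i$ for the divergence of $\delta$.

\begin{Prop} \label{Prop:Discrepancy}
The number $\sigma(F)$ is an integer, and the following statements hold.
\begin{enumerate}
    \item We have $e \cdot A_X(E)=A_V(F)-(p-1)\sigma(F)$.
    \item Suppose that $e=p$ and let $\pi$ be a uniformizer of $\calo_F$. Then $\ord_F(\delta\pi/\pi)=\sigma(F)$, and for all $f \in L^{\times}$ we have
    \[
        \ord_F\left(\frac{\delta f}{f}-\ord_F(f)\frac{\delta \pi}{\pi}\right)>\sigma(F).
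    \]
    In particular $\ord_F(\delta f/f)>\sigma(F)$ if and only if $p$ divides $\ord_F(f)$.
    \item We have $(p-1)\sigma(F) \le \ord_F(h)$.
    \item Suppose that $V=\aff^n$. If $\ord_F(\nabla \cdot \delta)>\sigma(F)$, then $A_X(E) \in \mathbb{Z}$. If $\nabla \cdot \delta=0$, then $K_X$ is Cartier.
\end{enumerate}
\end{Prop}
\begin{proof}
\textbf{Step 1: The number $\sigma(F)$.} Write $\delta=\pi^m\delta_1$, where $m=m(F) \in \mathbb{Z}$ and where $\delta_1$ is a derivation of $\calo_F$ whose image contains a unit. For $f=u\pi^j$ with $u \in \calo_F^{\times}$ we have
\[
    \frac{\delta f}{f}=j\frac{\delta \pi}{\pi}+\frac{\delta u}{u}, \qquad \ord_F\left(\frac{\delta u}{u}\right) \ge m.
\]
If $e=1$, then we may take $\pi \in K$. Then $\delta_1$ preserves the maximal ideal, so it sends some unit to a unit, and thus $\sigma(F)=m$. If $e=p$, then $\calo_F=\bigoplus_{i<p}\calo_E\pi^i$, because the nonzero elements of different summands have different orders modulo $p$. Hence $\delta_1(\calo_F) \subset \delta_1(\pi)\calo_F$, so $\delta_1\pi$ is a unit and $\sigma(F)=m-1$. This proves part (2). For part (3), choose $f$ with $\delta f \neq 0$ and note that
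\[
    \ord_F(h\,\delta f)=\ord_F(\delta^pf) \ge \ord_F(\delta f)+(p-1)\sigma(F).
\]

\textbf{Step 2: Comparing canonical forms.} Let $f \in L \setminus K$. If $g=P(f)$ with $P \in K[T]$, then $\delta g=P'(f)\delta f$, and $d(g^p)=P'(f)^pd(f^p)$ in $\Omega_K$. Therefore
\[
    \eta=(\delta f)^{-p}d(f^p) \in \Omega_K
\]
does not depend on $f$. The presentation $L=K[T]/(T^p-f^p)$ gives $\Omega_L=W \oplus L\,df$, where $W=(\Omega_K \otimes_K L)/L\eta$. Comparing dimensions, we see that $\eta \neq 0$. Moreover $W$ is the kernel of contraction with $\delta$, so the class of $df/\delta f$ modulo $W$ does not depend on $f$. We obtain an $L$-linear isomorphism
\[
    \theta:\Omega^n_K \otimes_K L \to \Omega^n_L, \qquad \theta(\eta \wedge \alpha)=\frac{df}{\delta f}\wedge \alpha \quad \text{for } \alpha \in \Omega_K^{n-1},
\]
which does not depend on $f$ either.

Now choose $f \in \calo_F$ such that $\delta_1f$ is a unit. Lemma \ref{Lem:Basis} gives $\calo_F=\calo_E[T]/(T^p-f^p)$, and hence
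\[
    \Omega_{\calo_F}=\big((\Omega_{\calo_E} \otimes \calo_F)/\calo_F\,d(f^p)\big) \oplus \calo_F\,df.
\]
This module is free, so $d(f^p)$ is part of a basis of $\Omega_{\calo_E}$. Choose $\alpha \in \Omega^{n-1}_{\calo_E}$ such that $d(f^p) \wedge \alpha$ generates $\Omega^n_{\calo_E}$. Then $df \wedge \alpha$ generates $\Omega^n_{\calo_F}$, and $\theta(d(f^p) \wedge \alpha)=(\delta f)^{p-1}df \wedge \alpha$. It follows that every nonzero $\varphi \in \Omega^n_K$ satisfies
\begin{equation} \label{Eq:Orders}
    \ord_F(\theta\varphi)=e \cdot \ord_E(\varphi)+(p-1)m.
\end{equation}

\textbf{Step 3: Proof of part (1).} A prime divisor on $V$ has $m=0$, by our assumption on $Z(\delta)$. Thus \eqref{Eq:Orders} gives $\divi_V(\theta\varphi)=q^{\ast}\divi_X(\varphi)$. Applying \eqref{Eq:Orders} to an arbitrary $F$, we find that
\[
    A_V(F)-1=e\,(A_X(E)-1)+(p-1)m.
\]
Part (1) follows by substituting $m=\sigma(F)$ if $e=1$, and $m=\sigma(F)+1$ if $e=p$. \smallskip

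\textbf{Step 4: Proof of part (4).} Write $\varphi=\eta \wedge \alpha$ with $\alpha \in \Omega_K^{n-1}$, and write $\theta\varphi=g\,dx_1 \wedge \dots \wedge dx_n$. The contraction of $\theta\varphi$ with $\delta$ is the image of $\alpha$ in $\Omega_L^{n-1}$. This form is closed, because the natural map $\Omega^n_K \to \Omega^n_L$ factors through $\bigwedge^nW=0$. In coordinates this says that
\[
    \delta g/g=-\nabla \cdot \delta.
\]
By Step 3 we have $A_X(E) \equiv -\ord_F(g)/e$ modulo $\mathbb{Z}$, so the first claim follows from part (2). If $\nabla \cdot \delta=0$, then $g \in K$ and $\divi_X(\varphi/g)=0$.
\end{proof}

\section{Zeros of multiplicative type} \label{Sec:Multiplicative}
We keep the notation of Section \ref{Sec:Quotients}. In this section we compute minimal log discrepancies at the zeros of $\delta$ near which it generates an action of $\mu_p$. The answer is the usual formula for cyclic quotient singularities, and we derive it from Proposition \ref{Prop:Discrepancy}.

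\subsection{The age formula} \label{Sec:Age} Assume that $\delta^p=\delta$, and let $\xi \in Z(\delta)$ be a point of codimension $c$ in $V$, with local ring $(\calo,\frakm)$. Then $\delta(\calo) \subset \frakm$, so $\delta$ acts on $\frakm/\frakm^2$ linearly over the residue field. The ideal $\frakm$ is the direct sum of its eigenspaces for $\delta$, so there is a regular system of parameters $f_1,\dots,f_c$ with
\[
    \delta f_i=a_if_i, \qquad a_i \in \fp.
\]
The $a_i$ are not all zero. Otherwise $\delta(\frakm^j) \subset \frakm^{j+1}$ for all $j$, and $\delta=\delta^p$ would force $\delta=0$. For $b \in \fp$ we write $[b]$ for its representative in $\{1,\dots,p\}$.

\begin{Lem} \label{Lem:Monomial}
Let $j \in \fp^{\times}$ and let $F$ be a monomial divisor for the $f_i$ whose weights satisfy $w_i \equiv ja_i$ modulo $p$. Then $e(F)=p$ and $\sigma(F)=0$.
\end{Lem}
\begin{proof}
If $u \in \calo$ and $M$ is a monomial of weight $w$, then $\delta(uM)=j^{-1}w\,uM+\delta(u)M$, and the last term has order greater than $w$. Hence $\delta f/f \equiv j^{-1}\ord_F(f)$ modulo the maximal ideal of $\calo_F$, first for nonzero $f \in \calo$ and then for all $f \in L^{\times}$. This shows that $\sigma(F)=0$, and that $p$ divides $\ord_F(f)$ for $f \in K^{\times}$.
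\end{proof}

\begin{Prop} \label{Prop:Age}
We have
\[
    \mld_{\xi}(X)=\min_{j \in \fp^{\times}} \frac{[ja_1]+\dots+[ja_c]}{p}.
\]
\end{Prop}
\begin{proof}
Let $\mu \le c$ be the right hand side, and let $j$ attain the minimum. The greatest common divisor $g$ of the $[ja_i]$ is prime to $p$, and $[g^{-1}ja_i] \le [ja_i]/g$, so $g=1$ by minimality. By Lemma \ref{Lem:Monomial} and part (1) of Proposition \ref{Prop:Discrepancy}, the monomial divisor with weights $[ja_i]$ gives a divisor over $X$ of log discrepancy $\mu$.

Conversely, let $F$ have center $\xi$. Parts (1) and (3) of Proposition \ref{Prop:Discrepancy} and \eqref{Eq:SNC} give
\[
    e \cdot A_X(E) \ge \sum_i \ord_F(f_i).
\]
If $e$ divides every $\ord_F(f_i)$, then $A_X(E) \ge c \ge \mu$. Otherwise $e=p$ and, say, $p \nmid \ord_F(f_1)$. Part (2) of Proposition \ref{Prop:Discrepancy} then shows that $a_1 \neq 0$, that $\sigma(F)=0$, and that $a_i=\ord_F(f_i) \cdot \delta\pi/\pi$ in the residue field of $\calo_F$ for all $i$. Thus $\ord_F(f_i) \equiv j'a_i$ modulo $p$ with $j'=\ord_F(f_1)/a_1 \in \fp^{\times}$, and again $A_X(E) \ge \mu$.
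\end{proof}

\subsection{Quotients of small dimension} We now drop the assumption that $\delta^p=\delta$. The next result explains why the dimension of our examples has to grow with $p$. It will not be used later.

\begin{Prop} \label{Prop:SmallDimension}
If $X=V/\delta$ is log canonical and $n(3n-1)/2<p-1$, then $x \mapsto \mld_x(X)$ is lower semicontinuous on $X(k)$.
\end{Prop}
\begin{proof}
The function $h$ is regular because $Z(\delta)$ has codimension at least two, and $\delta h=0$ because $\delta$ commutes with $\delta^p$. Let $x \in Z(\delta)$ be a closed point and suppose that $h(x)=0$. Then $\delta$ is nilpotent on $\frakm_x/\frakm_x^2$, so there are parameters $f_1,\dots,f_n$ with $\delta f_i \in (f_{i+1},\dots,f_n)+\frakm_x^2$. The monomial divisor $F$ with weights $n,n+1,\dots,2n-1$ has $\sigma(F) \ge 1$ and $A_V(F)=n(3n-1)/2$. Proposition \ref{Prop:Discrepancy} gives $A_X(E)<0$, which is a contradiction.

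So $h$ is a unit near $x$. Minimal log discrepancies are unchanged by \'etale morphisms, so we may adjoin a $(p-1)$-st root of $h$ to $\calo_X$, divide $\delta$ by it, and assume that $\delta^p=\delta$. Near $x$ we then have $\delta=\sum_ia_if_i\,\partial/\partial f_i$ for \'etale coordinates $f_i$. By Proposition \ref{Prop:Age}, the minimal log discrepancy is locally constant and at most $n$ on the closed points of $Z(\delta)$. It is equal to $n$ at all other closed points.
\end{proof}

\section{Counterexamples in positive characteristic} \label{Sec:Counterexamples}
In this section we prove Theorems \ref{Thm:IntroFourfold}, \ref{Thm:IntroAllPrimes} and \ref{Thm:IntroAdjunction}.

\subsection{Constructing the vector fields} \label{Sec:VectorFields} We define an integer $r$, a $k[\lambda]$-linear derivation $\epsilon$ of $k[\lambda,x_1,\dots,x_r]$ and weights $d_1,\dots,d_r$ by the following table. We take $r=2$ if $p \le 5$. If $p \ge 7$, then we let $r$ be the least positive integer with $r(r-1)/2 \ge p$ and we put $x_{r+1}=0$. In this case $5 \le r \le p-1$.
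\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|c}
    & \qquad\qquad\qquad \epsilon & (d_1,\dots,d_r) \\ \hline
    p=2 & \epsilon x_1=x_1(x_1+\lambda), \quad \epsilon x_2=x_2(x_2+\lambda) & (1,1) \\
    p=3 & \epsilon x_1=x_2, \quad \epsilon x_2=x_1(x_1^2+\lambda^2) & (1,2) \\
    p=5 & \epsilon x_1=x_2, \quad \epsilon x_2=x_1(x_1+\lambda^2) & (2,3) \\
    p \ge 7 & \epsilon x_i=i\lambda x_i+x_{i+1} & (0,1,\dots,r-1)
\end{array}
\]
If $x_i$ has weight $d_i$ and $\lambda$ has weight one, then $\epsilon x_i$ is homogeneous of weight $d_i+1$. In every case
\[
    d:=d_1+\dots+d_r \ge p.
\]
We put $a=p$ if $p \le 5$, and $a=r(r+1)/2$ if $p \ge 7$. Then $a \ge p$, and the divergence of $\epsilon$ is $a\lambda$.

\begin{Lem} \label{Lem:PClosed}
We have $\epsilon^p=\lambda^{p-1}\epsilon$.
\end{Lem}
\begin{proof}
Both sides are derivations, so it suffices to compare them on the $x_i$. If $p=2$, then $\epsilon^2x_i=(2x_i+\lambda)\epsilon x_i=\lambda\,\epsilon x_i$. If $p=3$ or $p=5$, then $x_2=\epsilon x_1$ and it is enough to consider $x_1$. For $p=3$ we get $\epsilon^3x_1=(3x_1^2+\lambda^2)x_2=\lambda^2x_2$. For $p=5$ we get
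\begin{align*}
    \epsilon^3x_1&=(2x_1+\lambda^2)x_2, \\
    \epsilon^4x_1&=2x_2^2+2x_1^3+3\lambda^2x_1^2+\lambda^4x_1, \\
    \epsilon^5x_1&=(10x_1^2+10\lambda^2x_1+\lambda^4)x_2=\lambda^4x_2.
\end{align*}
If $p \ge 7$, then $\epsilon$ acts on the $k(\lambda)$-span of the $x_i$ with the distinct eigenvalues $\lambda,2\lambda,\dots,r\lambda$. These are all roots of $T^p-\lambda^{p-1}T$.
\end{proof}

The following lemma is the reason for our choice of $\epsilon$. In it, we allow $\lambda$ to be specialized to any element of the field, including zero.

\begin{Lem} \label{Lem:Growth}
Let $v$ be a discrete valuation, trivial on $k$, of a field containing $k(x_1,\dots,x_r)$ and an element $\lambda$. Let $0<\sigma \le v(\lambda)$, and suppose that $v(x_i) \ge 0$ and $v(\epsilon x_i) \ge v(x_i)+\sigma$ for all $i$. Then $v(x_i) \ge d_i\sigma$ for all $i$.
\end{Lem}
\begin{proof}
If $p=2$, then $v(x_i+\lambda) \ge \sigma$ and so $v(x_i) \ge \sigma$. If $p=3$ or $p=5$, then $v(x_2) \ge v(x_1)+\sigma$ and hence $v(\epsilon x_2/x_1) \ge 2\sigma$. Since $v(\lambda^2) \ge 2\sigma$, this gives $v(x_1^2) \ge 2\sigma$ for $p=3$ and $v(x_1) \ge 2\sigma$ for $p=5$. The bound for $x_2$ follows. If $p \ge 7$, then $v(x_{i+1})=v(\epsilon x_i-i\lambda x_i) \ge v(x_i)+\sigma$ for $i<r$.
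\end{proof}

\begin{Rem}
For $p=2,3,5$, the quotient of $\aff^2$ by $\epsilon$ at $\lambda=0$ is a rational double point of type $D_4$, $E_6$, $E_8$ respectively, cf. \cite{Matsumoto}. For $\lambda \neq 0$ the quotient has singularities $4A_1$, $3A_2$, $2A_4$ respectively. These deformations do not exist in characteristic zero, where the Dynkin diagram of a nearby fiber is a subdiagram of the original one. We will not use this description.
\end{Rem}

\subsection{Minimal log discrepancies of the quotients} Fix positive integers $s$ and $N$, and put
\[
    V=\spec k[x_1,\dots,x_r,z_1,\dots,z_s,t], \qquad \lambda=t^N, \qquad \delta=\epsilon+\lambda\sum_{j=1}^sz_j\partial_{z_j}.
\]
We have $\delta t=0$ and $\nabla \cdot \delta=(a+s)\lambda$, and Lemma \ref{Lem:PClosed} gives $\delta^p=\lambda^{p-1}\delta$. Let $C \subset V$ be the $t$-axis and let $o \in C$ be the origin.

\subsubsection{} \label{Sec:Zeros} We describe the zeros of $\delta$. The set $Z_0=Z(\delta) \cap \{t=0\}$ is cut out in $\{t=0\}$ by $x_1=x_2=0$ if $p \le 5$, and by $x_2=\dots=x_r=0$ if $p \ge 7$.

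The set $Z(\delta) \cap \{t \neq 0\}$ is a disjoint union of curves on which the $z_j$ vanish, each mapping isomorphically to the punctured $t$-line. One of them is $C \setminus \{o\}$. If $p \ge 7$ there are no others, and $\delta/\lambda$ acts on the conormal bundle with eigenvalues $1,2,\dots,r$ and $s$ further eigenvalues $1$. If $p \le 5$, then the eigenvalues along each curve are $c,-c$ and $s$ further eigenvalues $1$. Here $c=1$, except that $c=2$ for the curve with $x_1=-\lambda^2$ when $p=5$.

In particular $Z(\delta)$ has codimension at least two, and so Section \ref{Sec:Prelim} applies to
\[
    X=X_{s,N}:=V/\delta.
\]

\begin{Lem} \label{Lem:KeyEstimate}
Let $F$ be a divisor over $V$ with center in $Z_0$, and let $E$ be the corresponding divisor over $X$. Then $\sigma(F) \le \ord_F(\lambda)$ and
\[
    e \cdot A_X(E) \ge \max\{\sigma(F),1\}+\ord_F(t)+\sum_{j=1}^s\ord_F(z_j).
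\]
\end{Lem}
\begin{proof}
Write $\sigma=\sigma(F)$. The first claim is part (3) of Proposition \ref{Prop:Discrepancy}. By part (1) of that proposition and \eqref{Eq:SNC}, it remains to show that
\begin{equation} \label{Eq:Bracket}
    \sum_{i=1}^r\ord_F(x_i)-(p-1)\sigma \ge \max\{\sigma,1\}.
\end{equation}
If $\sigma \le 0$, then this holds because $x_r$ vanishes on $Z_0$. If $\sigma>0$, then Lemma \ref{Lem:Growth} shows that the left hand side is at least $(d-p+1)\sigma \ge \sigma$.
\end{proof}

\begin{Thm} \label{Thm:Main}
The variety $X=X_{s,N}$ has dimension $r+s+1$ and the following properties.
\begin{enumerate}
    \item It is $\mathbb{Q}$-factorial and terminal. If $p$ divides $a+s$, then $K_X$ is Cartier.
    \item For $x \in C(k) \setminus \{o\}$ we have $\mld_x(X)=1+(a+s)/p$.
    \item If $N \ge s+1$, then $\mld_o(X) \ge s+2$, with equality if $p \le 5$.
\end{enumerate}
\end{Thm}
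\begin{proof}
\textbf{Parts (1) and (2):} We saw in Section \ref{Sec:Quotients} that $X$ is $\mathbb{Q}$-factorial and smooth away from $Z(\delta)$. The claim about $K_X$ follows from part (4) of Proposition \ref{Prop:Discrepancy}.

On $\{t \neq 0\}$ we have $(\delta/\lambda)^p=\delta/\lambda$, so we can apply Proposition \ref{Prop:Age} with the eigenvalues from Section \ref{Sec:Zeros}. For $j \in \fp^{\times}$ we have $[jc]+[-jc]=p$, and for $p \ge 7$ we have $[j]+[2j]+\dots+[rj] \ge r(r+1)/2$ because the terms are distinct. Hence the minimum is attained at $j=1$. So the minimal log discrepancy is $(a+s)/p>1$ at the generic points of the curves in $Z(\delta) \cap \{t \neq 0\}$. At their closed points there is one more eigenvalue $0$, and it is $1+(a+s)/p$.

Finally, let $F$ have center in $Z_0$. Since $t \in K$ vanishes on $Z_0$, we have $\ord_F(t) \ge e$, and Lemma \ref{Lem:KeyEstimate} gives $A_X(E)>1$. Thus $X$ is terminal. \medskip

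\textbf{Part (3):} Let $F$ have center $o$. We use Lemma \ref{Lem:KeyEstimate} and distinguish three cases.
\begin{itemize}
    \item If $e=1$, then each of the $s+2$ terms in the estimate is at least one, so $A_X(E) \ge s+2$.
    \item If $e=p$ and $\sigma(F)=\ord_F(\lambda)$, then
    \[
        p \cdot A_X(E) \ge (N+1)\ord_F(t) \ge (N+1)p \ge (s+2)p.
    \]
    \item Suppose that $e=p$ and $\sigma(F)<\ord_F(\lambda)$. Since $\delta z_j/z_j=\lambda$, part (2) of Proposition \ref{Prop:Discrepancy} shows that $p$ divides $\ord_F(z_j)$. Hence $p \cdot A_X(E) \ge 1+p+sp$, and so $A_X(E)>s+1$. Since $\nabla \cdot \delta=(a+s)\lambda$, part (4) of the same proposition shows that $A_X(E)$ is an integer. Therefore $A_X(E) \ge s+2$.
\end{itemize}
This proves the inequality. If $p \le 5$, then let $F$ be the monomial divisor that gives $x_i$ the weight $d_i$, and that gives $t$ and the $z_j$ the weight one. Then $A_V(F)=p+s+1$, and $\sigma(F) \ge 1$ because $\delta$ raises the order of each coordinate by at least one. Part (1) of Proposition \ref{Prop:Discrepancy} gives $e \cdot A_X(E) \le s+2$, so equality holds.
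\end{proof}

\begin{proof}[Proof of Theorems \ref{Thm:IntroFourfold} and \ref{Thm:IntroAllPrimes}]
We take $X=X_{s,s+1}$ with $s=n-r-1$. By Theorem \ref{Thm:Main}, the minimal log discrepancy at $o$ exceeds its value on $C(k) \setminus \{o\}$ by at least
\[
    J(s)=s+1-\frac{a+s}{p},
\]
which is increasing in $s$ and unbounded. If $p \le 5$, then $J(s)=s(1-1/p)$ is positive for all $n \ge 4$, and the case $n=4$ is Theorem \ref{Thm:IntroFourfold}.

If $p \ge 7$, then $(r-1)(r-2)/2 \le p-1$ by the minimality of $r$. Hence $r<\sqrt{2p}+2$, and so $n \ge \sqrt{2p}+4$ implies that $s \ge 2$. Moreover
\[
    a=\frac{(r-1)(r-2)}{2}+2r-1 \le (p-1)+2(p-1)-1=3p-4,
\]
so $J(s) \ge J(2) \ge 2/p>0$. In all cases $K_X$ is Cartier when $n \equiv r+1-a$ modulo $p$.
\end{proof}

\subsection{Inversion of adjunction} We now take $N=1$ and $X=X_{s,1}$. Let $V_0 \subset V$ and $S \subset X$ be the Cartier divisors defined by $t$. Since $q^{\ast}S=V_0$, the divisor $S$ is prime. The vector field $\delta$ restricts to a vector field $\delta_0$ on $V_0$ with $\delta_0^p=0$ and $\nabla \cdot \delta_0=0$. Its zero locus $Z_0$ has codimension at least two in $V_0$.

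\begin{Lem} \label{Lem:Normalization}
The natural homeomorphism $V_0/\delta_0 \to S$ is the normalization of $S$, and the different of $(X,S)$ is zero.
\end{Lem}
\begin{proof}
At a point of $V_0 \setminus Z_0$, Lemma \ref{Lem:Basis} gives $\calo_V=\bigoplus_{i<p}\calo_Xf^i$ with $\delta f$ a unit. Reducing modulo $t$ gives $\calo_{V_0}=\bigoplus_{i<p}\calo_Sf^i$. Hence $S$ is smooth at this point, and $\calo_S$ is the kernel of $\delta_0$ there. So $V_0/\delta_0 \to S$ is finite and birational with normal source. The different vanishes because $X$ and $S$ are both smooth at the codimension one points of $S$.
\end{proof}

\begin{Thm} \label{Thm:Adjunction}
The pair $(X,S)$ is purely log terminal, and
\[
    \mld_o(X,S) \le d-p+1+\frac{a+s}{p}, \qquad \mld_o(S^{\nu}) \ge s+1.
\]
In particular $\mld_o(X,S)<\mld_o(S^{\nu})$ for all sufficiently large $s$.
\end{Thm}
For $p=3$ and $p=5$ one can take $s=2$, and for $p=2$ one can take $s=3$.
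\begin{proof}
Let $E$ be an exceptional divisor over $X$. If its center lies in $Z_0$, then $A_{X,S}(E)>0$ by Lemma \ref{Lem:KeyEstimate}. The same holds for all other centers, because $X$ is terminal and because $X$ and $S$ are smooth along $S \setminus Z_0$. Thus $(X,S)$ is purely log terminal. \smallskip

For the first inequality, put $x_i'=x_i/t^{d_i}$ and $V'=\spec k[x_1',\dots,x_r',z_1,\dots,z_s,t]$. The birational morphism $V' \to V$ has Jacobian determinant $t^d$, and it sends the origin $o'$ to $o$. By homogeneity, $\delta'=\delta/t$ is regular on $V'$ and is given by the formula for $\delta$ with $x_i$ replaced by $x_i'$ and $\lambda$ replaced by $1$. It satisfies $(\delta')^p=\delta'$ and vanishes at $o'$. Its eigenvalues $a_i$ there are those listed for $C$ in Section \ref{Sec:Zeros}, together with the eigenvalue $0$ of $t$.

Choose parameters at $o'$ as in Section \ref{Sec:Age}, with $t$ among them, and let $F$ be the monomial divisor with weights $[a_i]$. Then $\ord_F(t)=p$ and $A_{V'}(F)=a+s+p$. By Lemma \ref{Lem:Monomial} we have $e(F)=p$ and $\sigma(F,\delta')=0$. Therefore $\sigma(F,\delta)=p$ and $A_V(F)=a+s+p+dp$, and Proposition \ref{Prop:Discrepancy} gives
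\[
    A_{X,S}(E)=\frac{a+s+p+dp-(p-1)p}{p}-1=d-p+1+\frac{a+s}{p}.
\]

For the second inequality, we apply Proposition \ref{Prop:Discrepancy} to $S^{\nu}=V_0/\delta_0$. Let $F$ be a divisor over $V_0$ with center $o$, and let $E$ be the corresponding divisor over $S^{\nu}$. The proof of \eqref{Eq:Bracket} applies with $\lambda=0$. The $z_j$ are killed by $\delta_0$, so $\ord_F(z_j) \ge e$. Hence $e \cdot A_{S^{\nu}}(E) \ge 1+se$. Since $\nabla \cdot \delta_0=0$, the number $A_{S^{\nu}}(E)$ is an integer, and so it is at least $s+1$.
\end{proof}
Together with Lemma \ref{Lem:Normalization}, this proves Theorem \ref{Thm:IntroAdjunction}.

\begin{Rem} \label{Rem:NotNormal}
The function $z_1$ on $S^{\nu}$ does not come from $S$. Indeed, if $\delta(z_1+tg)=0$ for some $g \in \calo(V)$, then $\delta g=-z_1$. This is impossible, because $\delta g$ vanishes on $Z_0$ and $z_1$ does not. Thus $S$ is not normal.
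\end{Rem}

\section{Counterexamples in mixed characteristic} \label{Sec:Mixed}
In this section we prove Theorem \ref{Thm:IntroMixed}. We work over $R=\mathbb{Z}[\zeta]$, with canonical divisors relative to $R$ and log discrepancies as in \cite[Section 2.1]{Kollar}. The inequality \eqref{Eq:SNC} remains valid for schemes that are smooth over $R$. We put $\lambda=\zeta-1$, so that $R/\lambda R=\fp$ and $p/\lambda^{p-1}$ is a unit.

\subsection{An explicit resolution} Let $n>p$ and let $V=\spec R[u_1,\dots,u_n,y_1,\dots,y_n]$. The automorphism $\gamma$ given by $\gamma(u_i)=\zeta u_i$ and $\gamma(y_i)=y_i+u_i$ has order $p$. It acts trivially on $Z=\{u_1=\dots=u_n=0\}$, and the group it generates acts freely on $V \setminus Z$. Hence $X=V/\langle \gamma \rangle$ is normal and $\mathbb{Q}$-factorial, and $V \to X$ is \'etale in codimension one. We identify the points of $Z$ with their images in $X$.

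Let $\widetilde{V}$ be the blow-up of $V$ along $Z$, with exceptional divisor $F$. Let $\widetilde{q}:\widetilde{V} \to Y$ be its quotient by $\gamma$ and let $E=\widetilde{q}(F)$. The induced morphism $\rho:Y \to X$ is proper and birational, with exceptional locus $E$.

\subsubsection{} By symmetry it suffices to describe the chart of $\widetilde{V}$ on which $F=\{u_1=0\}$. It is an affine space over $R$ with coordinates
\[
    y_1, \qquad b=u_1-\lambda y_1, \qquad w_i=u_i/u_1, \qquad y_i'=y_i-w_iy_1 \qquad (2 \le i \le n).
\]
All of these except $y_1$ are invariant under $\gamma$. So is
\[
    c=\frac{u_1^p-b^p}{\lambda^p}=\frac{(b+\lambda y_1)^p-b^p}{\lambda^p},
\]
which is a monic polynomial of degree $p$ in $y_1$ with coefficients in $R[b]$. It is the homogeneous form of the polynomial used in \cite{SOS} to deform Artin--Schreier covers to Kummer covers.

\begin{Lem} \label{Lem:Resolution}
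The corresponding chart of $Y$ is $\spec R[b,c,w_i,y_i']$, and $E$ is defined on it by $b^p+\lambda^pc=0$. Moreover
\[
    K_Y=\rho^{\ast}K_X+\frac{n-p}{p}E.
\]
\end{Lem}
\begin{proof}
The coordinate ring of the chart of $\widetilde{V}$ is free of rank $p$ over $R[b,c,w_i,y_i']$. The latter ring is normal and consists of invariants, so it is the ring of all invariants. The element $u_1^p=b^p+\lambda^pc$ generates a prime ideal of it, since it is linear in $c$ and $\lambda^p,b^p$ is a regular sequence. Thus it defines $E$, and $\widetilde{q}^{\ast}E=pF$.

Since $\partial c/\partial y_1=(p/\lambda^{p-1})u_1^{p-1}$, we have $K_{\widetilde{V}}=\widetilde{q}^{\ast}K_Y+(p-1)F$. On the other hand $K_{\widetilde{V}}=\widetilde{q}^{\ast}\rho^{\ast}K_X+(n-1)F$. The formula for $K_Y$ follows by comparing the two expressions.
\end{proof}

\subsection{Minimal log discrepancies} We can now compute the minimal log discrepancies along $Z$.

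\begin{Thm} \label{Thm:Mixed}
Let $x \in Z$ be a closed point of residue characteristic $\ell$. Then
\[
    \mld_x(X)=\begin{cases} n+2+(n-p)/p & \text{if } \ell \neq p, \\ n+2+(n-p) & \text{if } \ell=p. \end{cases}
\]
In particular $x \mapsto \mld_x(X)$ is not lower semicontinuous on the closed points of $X$.
\end{Thm}
\begin{proof}
Put $m=1$ if $\ell \neq p$, and $m=p$ if $\ell=p$. We claim that $E$ has multiplicity $m$ at every point of $\rho^{-1}(x)$. If $\ell \neq p$, then $\lambda$ is a unit at such a point and $E$ is smooth over $R$ there. If $\ell=p$, then $\lambda$ and $b=u_1-\lambda y_1$ vanish at the point. They are part of a regular system of parameters, so $b^p+\lambda^pc$ has multiplicity $p$.

The fiber $\rho^{-1}(x)$ is the image of a projective space of dimension $n-1$ under a finite morphism. It is therefore irreducible of codimension $n+2$ in the regular scheme $Y$. By Lemma \ref{Lem:Resolution} and \eqref{Eq:SNC}, every divisor $G$ over $X$ with center $x$ satisfies
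\[
    A_X(G)=A_Y(G)+\frac{n-p}{p}\ord_G(E) \ge n+2+\frac{n-p}{p}\,m.
\]
Equality holds for the divisor obtained by blowing up the generic point of the fiber, which proves the formula. The last claim follows because $n>p$ and because the closed points with $\ell \neq p$ are dense in $Z$.
\end{proof}

\end{document}
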